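\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}
\def\d{\partial}
\def\e{\varepsilon}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Nonuniqueness for the anisotropic Navier-Stokes system]
{Nonuniqueness of finite energy solutions for the anisotropic Navier-Stokes system in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
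We consider the incompressible Navier-Stokes system in the plane, with \emph{horizontal} viscosity only and \emph{no external force}. Its finite energy weak solutions are known to satisfy the energy equality. We prove that they are not unique. First, we establish global existence and compactness for bounded data of finite energy. Next, we construct compactly supported H\"older continuous data which generate uncountably many global solutions. These data may be arbitrarily small, and they are dense in the energy space. The proof exploits the fact that the horizontal velocity is forced by a horizontal derivative only. For short times it thus behaves like a passive scalar, whose vertical oscillations are able to amplify the vertical velocity from zero.
\end{abstract}
\maketitle

\section{Introduction}

In models of oceanic and atmospheric flows, the vertical eddy viscosity is much weaker than the horizontal one and is often dropped (see \cite{CDGG}). In the plane, once the remaining viscosity has been normalized, one is led to
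\begin{equation}\label{eq:ans}
\begin{cases}
\d_tu+u\cdot\nabla u-\d_1^2u+\nabla\Pi=0,\\
\dv u=0,\qquad u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $u=(u_1,u_2)$ is the velocity, $\Pi$ is the pressure and $(t,x)\in\R_+\times\R^2.$ Smooth solutions satisfy
\begin{equation}\label{eq:energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\d_1u\|_{L^2}^2\,ds=\|u_0\|_{L^2}^2.
\end{equation}
By a \emph{finite energy solution} we therefore mean a distributional solution which is weakly continuous in time with values in $L^2,$ and such that $u\in L^\infty(\R_+;L^2)$ and $\d_1u\in L^2(\R_+;L^2).$

With a full Laplacian, finite energy solutions are unique in dimension two \cite{LP}. For horizontal viscosity, the known uniqueness results require some vertical regularity. In dimension three, half a vertical derivative (in a suitable Besov sense) is enough, see \cite{CDGG,Iftimie,Paicu}. In dimension two, Danchin and Paicu \cite{DP} proved global well-posedness for \eqref{eq:ans}, even when coupled with a transported temperature, if the $L^p$ norms of the initial vorticity grow at most like $\sqrt p.$ Liang, Zhang and Zhu \cite{LZZ} treated all data such that $u_0$ and $\d_2u_0$ are in $L^2.$

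The energy class itself has been studied very recently. Demmel and Wiedemann \cite{DW} proved that \emph{every} finite energy solution satisfies \eqref{eq:energy}, and deduced weak-strong uniqueness (see also \cite{Liang}, and \cite{TW} for the half-plane). In these respects, \eqref{eq:ans} behaves like the classical Navier-Stokes system. To our knowledge, it has remained open whether two finite energy solutions with the same datum must coincide. Our main result answers this question in the negative.

\begin{theorem}\label{th:main}
Let $0<\alpha<1/8,$ $0<s<1/4$ and $\e>0.$ Let $v\in\cC_c^\infty(\R^2)$ be divergence free (possibly $v=0$). There exists a compactly supported divergence free field $u_0,$ smooth outside a horizontal segment, with
$$\|u_0-v\|_{C^\alpha}+\|u_0-v\|_{H^s}\leq\e,$$
for which System \eqref{eq:ans} has uncountably many global finite energy solutions. They all satisfy \eqref{eq:energy} and belong to $\cC(\R_+;L^p)$ for every $p\in[2,\infty[.$
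\end{theorem}

\begin{remark}
Unforced nonuniqueness has lately been obtained for the three-dimensional Navier-Stokes equations \cite{HWY,HQSZ1} and for the planar Euler equations with unbounded vorticity \cite{Choi,Coi,HQSZ2}. The situation here is different. The energy is critical for the Navier-Stokes scaling $u\mapsto\mu u(\mu^2t,\mu x)$ of \eqref{eq:ans}, while our data may be small and are subcritical. Our solutions even satisfy the Prodi-Serrin conditions.
\end{remark}

\begin{remark}
Taking a zero temperature or a zero magnetic field, one gets the same conclusion for the Boussinesq and MHD systems with horizontal viscosity. We do not claim that the exponents $1/8$ and $1/4$ are optimal. In particular, the range $1/4\leq s<1/2$ is not decided here.
\end{remark}

The energy provides no compactness in the vertical variable, so that even the existence of solutions for rough data requires an argument. We shall prove the following statement on the way.

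\begin{theorem}\label{th:exist}
Every divergence free $u_0\in L^2\cap L^\infty$ generates a global finite energy solution to \eqref{eq:ans}, which belongs to $\cC(\R_+;L^p)$ for all $p\in[2,\infty[.$
\end{theorem}

Both proofs start from the key idea of \cite{DP}: horizontal diffusion absorbs a source term which is a \emph{horizontal derivative}, and it does so in every $L^p$ at the cost of a factor $\sqrt p.$ In \cite{DP}, this is applied to the vorticity, which is forced by the buoyancy. It also applies to
$$\d_tu_1+u\cdot\nabla u_1-\d_1^2u_1=-\d_1\Pi,$$
as was exploited by Cao and Wu \cite{CW}. We draw two consequences. First, the growth of $\|u_1\|_{L^p}$ with $p$ is slow enough to prevent the creation of oscillations, which gives Theorem \ref{th:exist}. Second, $u_1$ is a passive scalar up to an error $O(\sqrt t),$ however rough the solution may be. As in \cite{DP}, the vertical derivatives of $u_2$ are handled through the relation $\d_2u_2=-\d_1u_1.$

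Here is how this leads to nonuniqueness. A wave $u_1\approx a\cos(kx_1+\lambda x_2)$ with $\lambda\gg k$ survives for a time $k^{-2}.$ During that time, a vertical velocity of size $w$ and length scale $1/k$ shifts its phase by $\lambda w/k^2.$ This alters the horizontal wave number, hence the damping rate, and the stress $u_1^2$ changes by $a^2\lambda w/k^2.$ In turn, that stress generates a vertical velocity of size $gw,$ where
$$g=a^2\lambda/k^3.$$
The gain $g$ may be large although $a$ is tiny. We place waves with the same $g$ and with $k\to\infty$ in disjoint strips which accumulate on a segment. The vertical velocity then obeys, to leading order, a discretely self-similar linear Volterra equation. For a suitable $g,$ that equation amplifies perturbations made at time $\tau$ by a negative power of $\tau,$ and it remains to let $\tau$ go to $0.$

Deriving nonuniqueness from a self-similar instability is the program of Jia and \v Sver\'ak \cite{JS}, carried out with a force in \cite{Vishik,ABC}. Lacunary data whose Reynolds stress acts on larger scales appear in the work of Coiculescu and Palasek \cite{CP}, and the large scale instability of an oscillating shear goes back to \cite{MS}. We shall not compute any unstable eigenvalue. Instead, we use that the growth exponent is a subharmonic function of the complexified parameter $g,$ in the spirit of Herman's method \cite{Herman}.

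\medbreak
Section \ref{s:bounded} deals with bounded data and contains the proof of Theorem \ref{th:exist}. The linear equation is studied in Section \ref{s:linear}, and Theorem \ref{th:main} is proved in Section \ref{s:osc}. Some inequalities and one explicit computation are gathered in the appendix.

\begin{notation}
The letter $C$ stands for a constant which may change from line to line, and $\|\cdot\|_{L^q_t(X)}$ is the norm of $L^q([0,t];X).$ We set
$$\cH f(t):=\int_0^te^{(t-s)\d_1^2}f(s)\,ds,\qquad\cA:=\d_1^2\d_2\Delta^{-1},\qquad\cB:=\d_1^3\Delta^{-1}.$$
Note that $\cH$ acts on each horizontal line separately.
\end{notation}

\section{The case of bounded data}\label{s:bounded}

In this section, we first derive estimates which involve no derivative of the data, and then deduce a compactness result. For later use, we allow for a horizontal force:
\begin{equation}\label{eq:forced}
\d_tu+u\cdot\nabla u-\d_1^2u+\nabla\Pi=-\d_1\Sigma\;e_1,\qquad\dv u=0.
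\end{equation}
If $u_0\in H^\infty$ and $\Sigma\in\cC(\R_+;H^\infty),$ there is a unique global solution in $\cC(\R_+;H^\infty),$ and it depends continuously on the data. This is proved as for the Euler equations, since the vorticity obeys the maximum principle. Such solutions will be called \emph{smooth}. We measure the force by
$$[\Sigma]_T:=\|\Sigma\|_{L^\infty_T(L^2\cap L^\infty)}+\|\d_1\Sigma\|_{L^2_T(L^2)}.$$

\subsection{A priori estimates}

Let $\cL:=\d_t+u\cdot\nabla-\d_1^2.$ Taking the divergence of \eqref{eq:forced}, then eliminating the pressure from the second component, we get
\begin{align}
-\Delta\Pi&=\dv\dv(u\otimes u)+\d_1^2\Sigma=2\dv(u_1\d_1u)+\d_1^2\Sigma,\label{eq:Pi}\\
\cL u_1&=-\d_1(\Pi+\Sigma),\label{eq:u1}\\
(\d_t-\d_1^2)u_2&=\cA(u_1^2-u_2^2+\Sigma)+(\d_1-2\cB)(u_1u_2).\label{eq:u2}
\end{align}

Let us recall the computation of \cite{DP}. If $\cL z=\d_1h+F$ and $p\geq2,$ then multiplying by $|z|^{p-2}z$ and using Young's inequality gives
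\begin{equation}\label{eq:DP0}
\frac1p\frac d{dt}\|z\|_{L^p}^p+\frac{p-1}2\int|z|^{p-2}(\d_1z)^2\leq\frac{p-1}2\int h^2|z|^{p-2}+\int|F||z|^{p-1},
\end{equation}
whence
\begin{equation}\label{eq:DP}
\|z(t)\|_{L^p}\leq\|z(0)\|_{L^p}+\sqrt p\,\|h\|_{L^2_t(L^p)}+\|F\|_{L^1_t(L^p)}.
\end{equation}
The bound \eqref{eq:plogp} below, and the strategy leading to it, are due to Cao and Wu \cite{CW}. We give a proof because we need to include the force and to know how the constants depend on the data.

\begin{proposition}\label{p:apriori}
Let $u$ be a smooth solution to \eqref{eq:forced} with $\|u_0\|_{L^2\cap L^\infty}+[\Sigma]_T\leq M.$ There exists $C=C(M,T)$ such that $\|\d_1u\|_{L^2_T(L^2)}\leq C$ and, for all $t\leq T$ and $p\in[2,\infty[,$
\begin{gather}
\|u(t)\|_{L^p}\leq Cp^2,\qquad\|\Pi(t)\|_{L^p}\leq Cp^5,\label{eq:Lp}\\
\|u_1(t)\|_{L^p}\leq C\sqrt{p\log p},\label{eq:plogp}\\
\|u_2(t)-e^{t\d_1^2}u_2(0)\|_{C^{1/4}}\leq C.\label{eq:holder}
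\end{gather}
\end{proposition}

\begin{proof}
The energy method bounds $u$ in $L^\infty_T(L^2)$ and $\d_1u$ in $L^2_T(L^2).$ By incompressibility, $\|\nabla u_2\|_{L^2}=\|\d_1u\|_{L^2}.$

\smallbreak\noindent\emph{1. The $L^4$ norm.}
Set $Y:=\|u\|_{L^4}^4,$ $D:=\||u|\d_1u\|_{L^2}^2,$ $D':=D+\|\d_1\Sigma\|_{L^2}^2$ and $m:=\|u\|_{L^2}\|\d_1u\|_{L^2}.$ We test \eqref{eq:forced} with $|u|^2u$ and integrate the horizontal derivatives by parts:
$$\frac14Y'+D\leq3D^{\frac12}\|(\Pi+\Sigma)u\|_{L^2}+\|\d_2\Pi\|_{L^2}\|u_2|u|^2\|_{L^2}.$$
By \eqref{eq:Pi}, we have $\|\Pi\|_{L^2}^2\leq C(1+Y)$ and $\|\nabla\Pi\|_{L^2}^2\leq CD'.$ The product estimate \eqref{eq:prod} gives
$$\|\Pi u\|_{L^2}^2+\|u_2|u|^2\|_{L^2}^2\leq Cm(1+Y)^{\frac12}D'^{\frac12}.$$
Hence $\frac14Y'+D\leq\frac12D'+C(1+m^2)(1+Y).$ As $m^2$ is integrable, $u$ is bounded in $L^\infty_T(L^4)$ and $\Pi$ in $L^2_T(H^1).$

\smallbreak\noindent\emph{2. Proof of \eqref{eq:Lp}.}
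From \eqref{eq:u1}, \eqref{eq:DP} and \eqref{eq:GN}, we get $\|u_1(t)\|_{L^p}\leq Cp.$ Next, \eqref{eq:u2} and \eqref{eq:smoothing} yield
$$\|u_2(t)\|_{L^p}\leq M+C\int_0^t(t-s)^{\frac1p-1}\,ds+C\int_0^t(t-s)^{-\frac12}\|u_1\|_{L^{2p}}\|u_2\|_{L^{2p}}\,ds.$$
By \eqref{eq:GN}, the norm of $u_2$ in $L_T^{2p/(p-1)}(L^{2p})$ is at most $C\sqrt p.$ So is the norm of $s^{-1/2}$ in $L^{2p/(p+1)}([0,T]).$ Thus $\|u_2(t)\|_{L^p}\leq Cp^2.$ The bound on $\Pi$ follows, since $\nabla^2\Delta^{-1}$ has norm at most $Cp$ on $L^p.$

\smallbreak\noindent\emph{3. Proof of \eqref{eq:plogp}.}
Let $X:=\|u_1\|_{L^p}$ and $Q:=1+\|\Pi\|_{H^1}.$ It suffices to show that
\begin{equation}\label{eq:X}
\frac d{dt}X^2\leq CQ^2\,p\log p\quad\hbox{whenever }\ X\geq1.
\end{equation}
If $Q\geq p^5,$ then $\|\Pi+\Sigma\|_{L^p}\leq CQ$ and \eqref{eq:X} follows from \eqref{eq:DP0}. Otherwise, write $\Pi=\Pi_\flat+\Pi_\sharp,$ where $\Pi_\flat$ contains the frequencies below $p^{11}.$ Then
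$$\|\Pi_\flat+\Sigma\|_{L^2\cap L^\infty}\leq CQ\sqrt{\log p}\quad\hbox{and}\quad\|\Pi_\sharp\|_{L^2}\|\Pi_\sharp\|_{H^1}\leq1/p.$$
Set $I:=\int|u_1|^{p-2}(\d_1u_1)^2.$ We use that $|u_1|^{p-2}\leq X^{p-2}+X^{-2}|u_1|^p,$ and apply \eqref{eq:prod} to $\Pi_\sharp$ and $|u_1|^{p/2}$:
$$\int\Pi_\sharp^2|u_1|^{p-2}\leq X^{p-2}+CX^{\frac p2-2}\sqrt I\leq CX^{p-2}+\frac I2\cdotp$$
Inserting these bounds in \eqref{eq:DP0} gives \eqref{eq:X}.

\smallbreak\noindent\emph{4. Proof of \eqref{eq:holder}.}
The field $z:=u-e^{t\d_1^2}u_0$ is divergence free and bounded in $L^8.$ Therefore $\|\nabla e^{r\d_1^2}z_2\|_{L^8}\leq Cr^{-1/2}$ for $r>0.$ By \eqref{eq:u2}, we also have $z_2=\cH\d_1G$ with $G$ bounded in $L^\infty_T(L^8),$ so that
$$\|z_2-e^{r\d_1^2}z_2\|_{L^8}\leq C\int_0^\infty\min(s^{-\frac12},rs^{-\frac32})\,ds\leq C\sqrt r.$$
Taking $r=|y|,$ we obtain $\|z_2(\cdot+y)-z_2\|_{L^8}\leq C|y|^{1/2}.$ We conclude by the embedding $B^{1/2}_{8,\infty}\hookrightarrow C^{1/4}.$
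\end{proof}

\subsection{Compactness and global existence}

The next statement, applied to mollified data with no force, implies Theorem \ref{th:exist}.

\begin{proposition}\label{p:compact}
Let $u^m$ be smooth solutions to \eqref{eq:forced}. Assume that $u_0^m$ is bounded in $L^\infty$ and tends to $u_0$ in $L^2,$ and that $[\Sigma^m]_T\to0$ for all $T.$ Then a subsequence converges in $\cC([0,T];L^p),$ for all $T>0$ and $p\in[2,\infty[,$ to a finite energy solution of \eqref{eq:ans} satisfying \eqref{eq:energy}.
\end{proposition}

\begin{proof}
By Proposition \ref{p:apriori}, $\d_tu^m$ is bounded in $L^2_T(H^{-1}).$ Up to extraction, $u^m(t)\rightharpoonup u(t)$ in $L^2,$ locally uniformly in $t,$ and $u$ inherits the bounds on $u^m.$ Set $d^m:=u^m-u.$ As $u_2^m$ is bounded in $L^2_T(H^1),$ the Aubin-Lions lemma shows that $d_2^m\to0$ in $L^2_{loc}.$ We may assume that $(d_1^m)^2\rightharpoonup R$ in $L^2_T(L^2)$ for all $T.$ Then $u$ solves \eqref{eq:forced} with $\Sigma=R.$ We claim that
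\begin{equation}\label{eq:energyR}
\|u(t)\|_{L^2}^2+2\int_0^t\|\d_1u\|_{L^2}^2=\|u_0\|_{L^2}^2+2\int_0^t\!\!\int R\,\d_1u_1.
\end{equation}
Indeed, let $J_\e$ be a mollifier in the variable $x_2.$ The field $J_\e u$ is in $L^2_T(H^1)$ and its time derivative is in $L^2_T(H^{-1}),$ so it satisfies an energy identity. The convection term contributes
$$\int_0^t\!\!\int J_\e(u_1u)\cdot\d_1J_\e u-\int_0^t\!\!\int\d_2J_\e(u_2u)\cdot J_\e u.$$
Since $\d_2u_2\in L^2_T(L^2)$ and $u\in L^\infty_T(L^4),$ the commutator lemma of \cite{DL} ensures that $\d_2J_\e(u_2u)-\d_2(u_2J_\e u)\to0$ in $L^2_T(L^{4/3}).$ The contribution thus tends to $-\frac12\int_0^t\!\int|u|^2\dv u=0,$ which proves \eqref{eq:energyR}.

Subtract \eqref{eq:energyR} from the energy identity for $u^m.$ By weak convergence,
$$\|d^m(t)\|_{L^2}^2+2\int_0^t\|\d_1d^m\|_{L^2}^2=-2\int_0^t\!\!\int(d_1^m)^2\d_1u_1+o(1)=4\int_0^t\!\!\int u_1d_1^m\,\d_1d_1^m+o(1).$$
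Consequently,
\begin{equation}\label{eq:defect}
\|d^m(t)\|_{L^2}^2+\int_0^t\|\d_1d^m\|_{L^2}^2\leq4\int_0^t\|u_1d^m\|_{L^2}^2+o(1).
\end{equation}
For $p\geq2,$ we have $\|u_1d^m\|_{L^2}^2\leq\|u_1\|_{L^{2p}}^2\|d^m\|_{L^2}^{2-4/p}\|d^m\|_{L^4}^{4/p}.$ By \eqref{eq:plogp} and Fatou's lemma, the locally bounded function $E(t):=\limsup\|d^m(t)\|_{L^2}^2$ satisfies
$$E(t)\leq C\int_0^t\mu(E(s))\,ds\quad\hbox{with}\quad\mu(r):=\inf_{p\geq2}r^{1-\frac2p}\,p\log p.$$
As in \cite{Yudo}, the choice $p=\log(1/r)$ shows that $\int_0dr/\mu(r)=\infty,$ and Osgood's lemma gives $E\equiv0.$ Hence $R=0,$ and $u$ satisfies \eqref{eq:ans} and \eqref{eq:energy}. By \eqref{eq:defect}, $\d_1u^m$ converges strongly, so that $\|u^m(t)\|_{L^2}\to\|u(t)\|_{L^2}$ locally uniformly. This gives convergence in $\cC([0,T];L^2),$ and in $\cC([0,T];L^p)$ by interpolation.
\end{proof}

\section{The linear model}\label{s:linear}

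This section is devoted to the linear equation which will govern the vertical velocity. We first define its growth exponent. Next, we show that this exponent takes any prescribed positive value for a suitable coupling constant. Finally, we localize in space.

\subsection{The growth exponent}

Fix a real function $\zeta\in\cC_c^\infty(]1,2[)$ with $\int\zeta^2=1,$ and a large integer $K\geq6.$ For $n\in\Z,$ set $k_n:=K^n$ and $\zeta_n(x):=\zeta(k_nx_2).$ The supports of the $\zeta_n$ are disjoint horizontal strips. Let $J:=\{\pm1,\pm2\}$ and
$$A_{n,j}:=e^{ik_nx_1-k_n^2t}+(-1)^je^{2ik_nx_1-4k_n^2t},\qquad A_{n,-j}:=\overline{A_{n,j}}\qquad(j=1,2).$$
These functions solve the horizontal heat equation, and
\begin{equation}\label{eq:flat}
\sum_{j\in J}|A_{n,j}|^2=4\bigl(e^{-2k_n^2t}+e^{-8k_n^2t}\bigr)\quad\hbox{does not depend on }x.
\end{equation}
We introduce the operators
$$\cR_nw:=k_n^3\zeta_n^2\sum_{j\in J}\frac j{2i}A_{n,-j}\,\cH(A_{n,j}w),\qquad\cR:=\sum_{n\in\Z}\cR_n,\qquad\cK:=\cH\cA\cR.$$
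They act on bounded complex functions on slabs $[\tau,T]\times\R^2$ with $0<\tau<T<\infty,$ extended by $0$ for $t<\tau.$ They are causal and preserve real functions. Moreover, $\cK$ commutes with the dilation $w\mapsto w(K^2t,Kx).$

For $\gamma\geq0,$ set
$$\|w\|_\gamma:=\|t^{-\gamma}w\|_{L^\infty([\tau,T]\times\R^2)}.$$
For an operator, $\|\cdot\|_\gamma$ denotes the supremum \emph{over all slabs} of the associated operator norms. As $|A_{n,j}|\leq2e^{-k_n^2t},$ we have
\begin{equation}\label{eq:R}
|\cR_nw(t)|\leq\frac C{1+\gamma}k_n^3e^{-k_n^2t}t^{1+\gamma}\|w\|_\gamma,\qquad\sum_n\|\cR_nw(t)\|_{L^\infty}\leq\frac C{1+\gamma}t^{\gamma-\frac12}\|w\|_\gamma.
\end{equation}
Since $\int_0^1(1-s)^{-1/2}s^{\gamma-1/2}\,ds\leq C(1+\gamma)^{-1/2},$ Inequality \eqref{eq:smoothing} gives
\begin{equation}\label{eq:K}
\|\cK\|_\gamma\leq C(1+\gamma)^{-\frac32}.
\end{equation}
On a given slab, all the norms $\|\cdot\|_\gamma$ are equivalent. Hence
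$$\cS(g):=(I-g\cK)^{-1}=\sum_{N\geq0}g^N\cK^N$$
is an entire function of $g\in\C$ on each slab. Let $s_L(g)\geq1$ be its norm on $L^\infty([1,L]\times\R^2).$ The \emph{growth exponent} is
$$b(g):=\limsup_{L\to\infty}\frac{\log s_L(g)}{\log L}\cdotp$$
As $s_L$ increases with $L,$ one may restrict $L$ to integers. We have
\begin{equation}\label{eq:b}
\gamma>b(g)\ \Longrightarrow\ \|\cS(g)\|_\gamma<\infty\ \Longrightarrow\ \gamma\geq b(g).
\end{equation}
The second implication follows from $s_L(g)\leq L^\gamma\|\cS(g)\|_\gamma.$ For the first one, take $b(g)<\gamma'<\gamma$ and cut $f$ into pieces $f_m$ supported in $K^{2m}\leq t<K^{2m+2}.$ By dilation invariance,
$$|\cS(g)f_m(t)|\leq C(K^{-2m}t)^{\gamma'}K^{2m\gamma}\|f\|_\gamma,$$
and it suffices to sum over those $m$ for which $K^{2m}\leq t.$

\subsection{Choice of the coupling constant}

The only quantitative information that we need is that $\cK$ is not quasinilpotent for the norms $\|\cdot\|_\gamma.$ This is proved in the appendix.

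\begin{lemma}\label{l:lower}
If $K$ is large enough, then for all $\gamma\geq0$ there exists $c>0$ such that $\|\cK^N\|_\gamma\geq c^N$ for all $N\geq1.$
\end{lemma}

From now on, $K$ is fixed accordingly.

\begin{proposition}\label{p:g}
For every $\beta_0>0,$ there exists $g>0$ such that $b(g)=\beta_0$ and $b\leq\beta_0$ on $[0,g].$
\end{proposition}

\begin{proof}
By \eqref{eq:K}, we have $\|\cS(g)\|_\gamma\leq2$ for $\gamma=C(1+|g|^{2/3}).$ So the subharmonic functions $\log s_L/\log L,$ $L\geq2,$ are locally uniformly bounded, and
\begin{equation}\label{eq:order}
0\leq b(g)\leq C(1+|g|^{\frac23}).
\end{equation}
By Fatou's lemma, $b$ has the sub-mean value property. If $\|\cS(g)\|_\gamma$ is finite, a Neumann series shows that it is bounded near $g.$ In view of \eqref{eq:b}, $b$ is thus upper semicontinuous. Hence $b$ is subharmonic on $\C.$

Assume that $b<\gamma$ on $\C$ for some $\gamma.$ Then $\|\cS(g)\|_\gamma$ is bounded on each circle $|g|=r,$ and Cauchy's inequalities give $\|\cK^N\|_\gamma\leq C_rr^{-N}.$ For large $r,$ this contradicts Lemma \ref{l:lower}. So $b$ is unbounded on $\C.$

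It is then unbounded on $\R.$ Otherwise, by \eqref{eq:order}, the maximum principle would apply to $b(g)-\e\,{\rm Re}\,(\mp ig)^{3/4}$ in the half-planes $\pm{\rm Im}\,g>0,$ and letting $\e$ go to $0$ would bound $b$ on $\C.$ Furthermore, $b$ is even, because the reflection $x_1\mapsto-x_1$ conjugates $\cK$ to $-\cK.$

As $b(0)=0$ and $b$ is upper semicontinuous, there is a smallest $g>0$ such that $b(g)\geq\beta_0.$ Now, a connected plane set with more than one point is non-thin at every point of its closure \cite[Theorem 3.8.3]{Ransford}. Applied to $[0,g[,$ this means that $b(g)=\limsup_{g'\uparrow g}b(g')\leq\beta_0.$
\end{proof}

\subsection{Localized estimates}

Let $\Omega:=[-4,4]\times[-2,2].$ Fix $\chi\in\cC_c^\infty(]-5,5[\times]-3,3[)$ with values in $[0,1],$ equal to $1$ on $\Omega,$ and independent of $x_2$ for $|x_2|\leq2.$ Note that $\chi\zeta_n=0$ if $n<0.$ We set
$$\cK_\chi w:=\cH\cA\bigl(\chi\cR(\chi w)\bigr).$$

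\begin{proposition}\label{p:local}
Let $0<\beta<\beta_0<\beta_1,$ and let $g$ be given by Proposition \ref{p:g}. There exist $T_0\in]0,1]$ and $C$ such that the following holds for all $T\leq T_0.$
\begin{enumerate}
\item[(i)] On any slab $[\tau,T]\times\R^2,$ we have $\|w\|_{\beta_1}\leq C\|w-g\cK_\chi w\|_{\beta_1}.$
\item[(ii)] There exist $\tau_m\to0,$ $T_m\in[K^{-2}T,T],$ real functions $f_m\in\cC_c^\infty(]\tau_m,\infty[\times\R^2)$ and real continuous functions $V_m$ on $[\tau_m,T_m]\times\R^2$ such that
\begin{gather*}
|f_m|\leq\tau_m^\beta,\qquad\|V_m\|_\beta\leq1,\qquad\|V_m(T_m)\|_{L^\infty}\geq T_m^\beta/4,\\
\|V_m-g\cK_\chi(V_m+f_m)\|_{\beta+\frac14}\leq C.
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\phi(x)$ be bounded, with $C^{1/2}$ seminorm $[\phi].$ The heat kernel and the kernel \eqref{eq:kernel} have finite moments of order $1/2.$ So the commutators of $\phi$ with $e^{t\d_1^2}$ and $e^{t\d_1^2}\cA$ have norms at most $C[\phi]t^{1/4}$ and $C[\phi]t^{-1/4}$ on $L^\infty.$ By \eqref{eq:R}, we deduce that
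\begin{equation}\label{eq:com}
\begin{gathered}
\|[\phi,\cK]w\|_{\gamma+\frac14}+\|[\phi,\cK_\chi]w\|_{\gamma+\frac14}\leq C[\phi]\|w\|_\gamma,\\
\|\cK_\chi w-\cK(\chi^2w)\|_{\gamma+\frac14}\leq C\|w\|_\gamma.
\end{gathered}
\end{equation}

\noindent\emph{1. Proof of (i).}
Let $f:=w-g\cK_\chi w,$ $x^0\in\R^2$ and $r\in]0,1].$ Take a cut-off $\phi$ equal to $1$ on $B(x^0,r)$ and supported in $B(x^0,2r),$ with $[\phi]\leq Cr^{-1/2}.$ Set $g':=g\chi^2(x^0)\in[0,g].$ From \eqref{eq:com} and \eqref{eq:K}, we get
$$\|(I-g'\cK)(\phi w)\|_{\beta_1}\leq\|f\|_{\beta_1}+C\bigl(r+r^{-\frac12}T^{\frac14}\bigr)\|w\|_{\beta_1}.$$
By \eqref{eq:b}, $\|\cS(g')\|_{\beta_1}$ is finite on $[0,g],$ hence bounded there by compactness. We apply $\cS(g')$ and take the supremum over $x^0.$ Choosing first $r$ and then $T_0$ small, we absorb the last term.

\smallbreak\noindent\emph{2. Growing solutions without cut-off.}
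Since $b(g)>\beta,$ there are $L\to\infty$ and functions $f$ on $[1,L]\times\R^2,$ with $|f|\leq1,$ for which $V:=\cS(g)f-f$ satisfies $M:=\|V\|_\beta\to\infty.$ Note that $V$ is continuous and that
\begin{equation}\label{eq:V}
V=g\cK(V+f).
\end{equation}
One may take $f$ real. One may also take $f\in\cC_c^\infty(]1,L[\times\R^2),$ because bounded a.e.\ convergence of $f$ entails pointwise convergence of $V,$ by dominated convergence.

Choose $t_*\leq L$ with $\|V(t_*)\|_{L^\infty}\geq Mt_*^\beta/2.$ Then $t_*\to\infty,$ since $\cS(g)$ is bounded on each slab. Let $\tau\in K^{2\Z}$ be such that $T':=\tau t_*\in[K^{-2}T,T].$ Replace $(V,f)$ by $M^{-1}\tau^\beta(V,f)(t/\tau,x/\sqrt\tau).$ Then $\tau\to0,$ \eqref{eq:V} holds on $[\tau,T'],$ and
$$|f|\leq\tau^\beta,\qquad\|V\|_\beta\leq1,\qquad\|V(T')\|_{L^\infty}\geq T'^\beta/2.$$

\noindent\emph{3. Proof of (ii).}
By \eqref{eq:R}, $|\cR(V+f)|$ is bounded by $Ct^{\beta+1}$ for $|x_2|\geq1/2,$ and by $Ct^{\beta-1/2}$ everywhere. So \eqref{eq:kernel} gives $|V|\leq Ct^{\beta+1/2}$ for $|x_2|\geq1.$ If $T_0$ is small, we thus have $|V(T',x)|\geq T'^\beta/4$ at some point $x$ with $|x_2|\leq1$ and $|x_1-2\pi q|\leq\pi,$ $q\in\Z.$

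Fix a smooth cut-off $\phi$ supported in $\Omega$ and equal to $1$ on $[-\pi,\pi]\times[-1,1].$ Multiply $V$ and $f$ by $\phi(x_1-2\pi q,x_2).$ By \eqref{eq:com}, \eqref{eq:V} still holds up to an error bounded by $Ct^{\beta+1/4}.$ For functions supported in $|x_2|\leq2,$ only the $\cR_n$ with $n\geq0$ contribute, and their coefficients are $2\pi$-periodic in $x_1.$ So we may translate back to $\Omega.$ There $\chi=1,$ and \eqref{eq:com} allows us to replace $\cK$ by $\cK_\chi.$
\end{proof}

\section{The case of oscillating data}\label{s:osc}

We now prove Theorem \ref{th:main}. After defining the datum, we show that the vertical velocity obeys the linear model as long as it is small. The conclusion will follow from Propositions \ref{p:compact} and \ref{p:local}.

\subsection{Construction of the datum}

After a translation, one may assume that $\Supp v$ and $\Supp\chi$ are disjoint. Fix
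\begin{equation}\label{eq:param}
\frac34<\beta<\beta_0<\beta_1<1\quad\hbox{with}\quad\alpha<\frac12-\frac3{8\beta}\quad\hbox{and}\quad s<\frac12-\frac1{4\beta},
\end{equation}
and let $g$ be given by Proposition \ref{p:g}. For $\Lambda\geq1$ and $n\geq0,$ define $\lambda_n$ and $a_n>0$ by
$$\lambda_n:=\Lambda k_n^{4\beta},\qquad a_n^2\lambda_n=gk_n^3.$$
Thus $\lambda_n\geq k_n^3,$ and $a_n=(g/\Lambda)^{1/2}k_n^{3/2-2\beta}$ decays geometrically. We set
$$U:=\sum_{n\geq0}(\d_2\psi_n,-\d_1\psi_n)\quad\hbox{with}\quad\psi_n:=\frac{a_n}2\chi\zeta_n\sum_{j\in J}\frac{A_{n,j}\,e^{ij\lambda_nx_2}}{ij\lambda_n},$$
and $u_0:=v+U(0).$ The $n$-th term of $U(0)$ has norm at most $Ca_n\lambda_n^\alpha$ in $C^\alpha,$ and $Ca_n\lambda_n^sk_n^{-1/2}$ in $H^s.$ By \eqref{eq:param}, both series converge, and their sums tend to $0$ as $\Lambda\to\infty.$ We fix $\Lambda$ so that $u_0-v$ is as small as required. From now on, constants may depend on $v$ and on all the above parameters.

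When working on the $n$-th strip, we drop the index $n$ from $a_n,$ $k_n,$ $\lambda_n$ and $A_{n,j}.$ There, we have
\begin{equation}\label{eq:U}
\begin{gathered}
|\d_1^l\d_2^{l'}U_1|+\frac\lambda k|\d_1^l\d_2^{l'}U_2|\leq C_{l,l'}\,ak^l\lambda^{l'}e^{-k^2t},\\
|(\d_t-\d_1^2)U_1|+\frac\lambda k|(\d_t-\d_1^2)U_2|\leq Cak\,e^{-k^2t}.
\end{gathered}
\end{equation}
In the second line, we used that at least one derivative must fall on $\chi.$ It follows that $U(t)\in\cC_c^\infty$ for $t>0,$ that $U$ is bounded and belongs to $\cC(\R_+;L^2),$ and that $U_2(t)$ is bounded in $C^{1/4}.$ Since $a\lambda=Ck^{3/2+2\beta},$ we also have
\begin{equation}\label{eq:U2}
|\d_1U_1|\leq Ct^{-\frac12},\quad|\d_2U_1|\leq Ct^{-\frac34-\beta},\quad|x_2\d_2U_1|\leq Ct^{-\frac14-\beta},\quad|U_2|\leq C|x_2|.
\end{equation}

\subsection{Reduction to the linear model}

Let $\tau\in]0,1[,$ and let $f\in\cC_c^\infty(]\tau,\infty[\times\R^2)$ be real with $|f|\leq\tau^\beta.$ We consider the smooth solution $u$ to \eqref{eq:forced} on $[\tau,\infty[$ with
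\begin{equation}\label{eq:approx}
u(\tau)=v+U(\tau),\qquad\Sigma:=g\chi\cR(\chi f).
\end{equation}
The function $\Sigma$ is smooth and supported in $\Supp\chi.$ Arguing as for \eqref{eq:R}, we get $|\Sigma|\leq C\tau^\beta t^{-1/2}$ and $|\d_1\Sigma|\leq C\tau^\beta(t^{-1}+t^{-1/2}).$ Therefore
\begin{equation}\label{eq:Sigma}
[\Sigma(\tau+\cdot)]_T\leq C_T\,\tau^{\beta-\frac12}\quad\hbox{for all }\ T>0.
\end{equation}

\begin{proposition}\label{p:reduction}
Let $w:=u-v-U$ and $T\in]\tau,1].$ If $\|w_2\|_\beta\leq2$ on $[\tau,T]\times\R^2,$ then on this slab
$$\|w_2-g\cK_\chi(w_2+f)\|_{\beta_1}\leq C,$$
where $C$ does not depend on $\tau,$ $T$ or $f.$
\end{proposition}

\begin{proof}
In this proof, time integrals start from $\tau,$ and the notation $G=O(t^\gamma)$ means that
$$\|G(t)\|_{L^p}\leq C_p\,t^\gamma\quad\hbox{for all }\ t\in[\tau,T]\ \hbox{ and }\ p\in[2,\infty[,$$
with $C_p$ independent of $\tau,$ $T$ and $f.$ By H\"older's inequality, such bounds may be multiplied. Proposition \ref{p:apriori} shows that $u,$ $\Pi$ and $\Sigma$ are $O(1),$ and that $w_2$ is bounded in $C^{1/4}.$ Recall also that $w(\tau)=0.$

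\smallbreak\noindent\emph{1. The horizontal velocity.}
From \eqref{eq:u1}, we get
\begin{equation}\label{eq:w1}
\cL w_1=-w_2\d_2U_1-\d_1(\Pi+\Sigma)+F,
\end{equation}
where, by \eqref{eq:U},
$$F:=-u_1\d_1U_1-U_2\d_2U_1-(\d_t-\d_1^2)U_1-u\cdot\nabla v_1+\d_1^2v_1=O(t^{-\frac12}).$$
As $w_2\d_2U_1=O(t^{-3/4}),$ Inequality \eqref{eq:DP} gives $w_1=O(t^{1/4}).$

Next, let $\rho$ be one of the functions $\arctan x_2,$ $v_1$ or $v_2.$ By \eqref{eq:U2}, we have $\rho w_2\d_2U_1=O(t^{-1/4}).$ Hence
$$\cL(\rho w_1)=\rho\cL w_1+(u\cdot\nabla\rho+\d_1^2\rho)w_1-2\d_1(w_1\d_1\rho)=\d_1O(1)+O(t^{-\frac12}),$$
and \eqref{eq:DP} yields $\rho w_1=O(t^{1/2}).$ We have thus proved that
\begin{equation}\label{eq:w1bound}
w_1=O(t^{\frac14}),\qquad(|U_2|+|v|)\,w_1=O(t^{\frac12}).
\end{equation}

\noindent\emph{2. The vertical velocity.}
Let us call $G$ \emph{negligible} if $\cH\cA G=O(t).$ Up to operators which are bounded on $L^p,$ $\cA$ is $\d_1$ and $\cA\d_2$ is $\d_1^2.$ So $G$ is negligible in each of the following cases:
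\begin{enumerate}
\item[(a)] $G=O(t^{1/2})$ or $\d_1G=O(1)$;
\item[(b)] $G=\d_2G',$ with $\d_1G'=O(t^{1/2})$ or $\d_1^2G'=O(1).$
\end{enumerate}
In case (a), we also have $\cH(\d_1-2\cB)G=O(t).$ Since $v$ and $U$ have disjoint supports,
\begin{align*}
u_1u_2&=v_1v_2+U_1U_2+u_1w_2+(v_2+U_2)w_1,\\
u_2^2&=v_2^2+U_2^2+(u_2+v_2+U_2)w_2,\\
u_1^2&=v_1^2+2v_1w_1+w_1^2+U_1^2+2U_1w_1.
\end{align*}
By \eqref{eq:U} and \eqref{eq:w1bound}, all these terms satisfy (a), except for $U_1^2$ and $2U_1w_1.$

Let us check that $U_1^2$ is negligible. On the $n$-th strip, set
$$\Theta:=\frac a2\chi\zeta_n\sum_{j\in J}A_je^{ij\lambda x_2},\qquad\Theta':=\frac a2\chi\zeta_n\sum_{j\in J}ij\lambda A_je^{ij\lambda x_2}.$$
Then $|\d_1(U_1^2-\Theta^2)|\leq Ca^2k^2/\lambda\leq C.$ Expand $\Theta^2=\sum_{|q|\leq4}c_qe^{iq\lambda x_2}.$ Thanks to \eqref{eq:flat}, $\d_1c_0$ is bounded uniformly in $n.$ For $q\neq0,$ we use the identity
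\begin{equation}\label{eq:ipp}
c\,e^{iq\lambda x_2}=\d_2\Bigl(\frac{c\,e^{iq\lambda x_2}}{iq\lambda}\Bigr)-\frac{\d_2c\;e^{iq\lambda x_2}}{iq\lambda}\cdotp
\end{equation}
As $|\d_1\nabla c_q|\leq Ck^2\leq C\lambda,$ the two terms satisfy (b) and (a) respectively. The strips being disjoint, the same is true after summation over $n.$

Finally, $(\d_t-\d_1^2)(v_2+U_2)=O(1).$ So \eqref{eq:u2} reduces to
\begin{equation}\label{eq:w2}
w_2=\cH\cA(2U_1w_1+\Sigma)+O(t).
\end{equation}

\noindent\emph{3. Linearization of the stress.}
Write the convection term of \eqref{eq:w1} in divergence form and apply $\cH.$ We get
$$w_1=-\cH(w_2\d_2U_1)-\d_2h+O(t^{\frac12})\quad\hbox{with}\quad h:=\cH(u_2w_1).$$
We claim that $U_1\d_2h=\d_2(U_1h)-h\,\d_2U_1$ is negligible. As $u_2w_1=O(t^{1/2}),$ we have $h=O(t^{3/2})$ and $\d_1h=O(t).$ Thus $\d_1(U_1h)=O(t),$ and (b) applies to the first term. For the second one, we split $u_2$ into $w_2+U_2+v_2$:
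\begin{itemize}
\item by \eqref{eq:U2}, $\d_2U_1\,\cH(w_2w_1)=O(t^{-\frac34-\beta}\,t^{\beta+\frac54})=O(t^{\frac12})$;
\item since $\cH$ acts within each strip, \eqref{eq:U} gives
$$|\d_2U_1\,\cH(U_2w_1)|\leq C\sup_n\bigl(a_n^2k_ne^{-k_n^2t}\bigr)\,\cH|w_1|=O(t^{\frac34});$$
\item $\d_2U_1\,\cH(v_2w_1)=O(t^\gamma)$ for all $\gamma,$ because of the Gaussian decay of the heat kernel and of the positive distance between $\Supp v$ and $\Supp\chi.$
\end{itemize}
This proves the claim. So in \eqref{eq:w2}, one may replace $2U_1w_1$ by $-2U_1\cH(w_2\d_2U_1).$

\smallbreak\noindent\emph{4. Averaging.}
On the $n$-th strip, $\lambda|U_1-\Theta|+|\d_2U_1-\Theta'|\leq Cak\,e^{-k^2t}.$ Replacing $U_1$ by $\Theta$ and $\d_2U_1$ by $\Theta'$ thus creates an error bounded by $Ca^2ke^{-k^2t}t^{1+\beta}\leq Ct^{1/2},$ which is negligible. Because $a^2\lambda=gk^3,$ we are left with
$$-2\Theta\,\cH(w_2\Theta')=g\sum_{j,j'\in J}\frac j{2i}\,c_{jj'}\,e^{i(j+j')\lambda x_2},\qquad c_{jj'}:=k^3\zeta_n^2\,\chi A_{j'}\,\cH(\chi A_jw_2).$$
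The terms with $j'=-j$ add up to $g\chi\cR_n(\chi w_2).$ To the other ones, we apply \eqref{eq:ipp}. First,
$$\lambda^{-1}|\d_1c_{jj'}|\leq Ce^{-k^2t}\bigl(kt^{1+\beta}+t^{\frac12+\beta}\bigr)\leq Ct^{\frac12},$$
so that (b) applies to the first term of \eqref{eq:ipp}. The same bound holds for the part of $\lambda^{-1}\d_2c_{jj'}$ in which the derivative falls on $\zeta_n^2.$ When it falls on $w_2,$ incompressibility gives
$$\cH(\chi A_j\d_2w_2)=-\cH\d_1(\chi A_jw_1)+\cH\bigl(w_1\d_1(\chi A_j)\bigr).$$
As $|\d_1(\chi A_j)|\leq Ct^{-1/2},$ this is $O(t^{3/4})$ uniformly in $n.$ Since $\sum k_n^3/\lambda_n<\infty,$ the sum over $n$ of these contributions satisfies (a). Recalling the definition of $\Sigma,$ we conclude that
$$e:=w_2-g\cK_\chi(w_2+f)=O(t).$$

\noindent\emph{5. The uniform bound.}
By \eqref{eq:R} and because $\beta>1/2,$ the function $\chi\cR(\chi(w_2+f))$ is bounded in $L^8.$ Hence, by \eqref{eq:HA}, $e$ is bounded in $C^{1/4}.$ Interpolation gives
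$$\|e(t)\|_{L^\infty}\leq C\|e(t)\|_{L^p}^{\frac p{p+8}}\|e(t)\|_{C^{1/4}}^{\frac8{p+8}}\leq C_p\,t^{\frac p{p+8}},$$
and it suffices to take $p$ so large that $p/(p+8)\geq\beta_1.$
\end{proof}

\subsection{A continuum of solutions}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $T\leq T_0,$ and let $\tau_m,$ $T_m,$ $f_m$ and $V_m$ be given by Proposition \ref{p:local}. Up to extraction, $T_m\to T_*>0.$ For $\mu\in[0,1],$ let $u^{m,\mu}$ be the solution defined by \eqref{eq:approx} with $\tau=\tau_m$ and $f=\mu f_m.$ Set $w^{m,\mu}:=u^{m,\mu}-v-U.$

Consider a slab $[\tau_m,T']\times\R^2,$ $T'\leq T_m,$ on which $\|w_2^{m,\mu}\|_\beta\leq2.$ As $\beta+1/4>\beta_1,$ Propositions \ref{p:reduction} and \ref{p:local}(ii) give
$$\|(I-g\cK_\chi)(w_2^{m,\mu}-\mu V_m)\|_{\beta_1}\leq C.$$
By Proposition \ref{p:local}(i), we get $\|w_2^{m,\mu}-\mu V_m\|_{\beta_1}\leq C_1,$ with $C_1$ independent of $m,$ $\mu,$ $T'$ and $T.$ We fix $T$ so that $C_1T^{\beta_1-\beta}\leq1/16.$ Then
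\begin{equation}\label{eq:final}
\|w_2^{m,\mu}(t)-\mu V_m(t)\|_{L^\infty}\leq t^\beta/16
\end{equation}
on $[\tau_m,T'],$ and in particular $\|w_2^{m,\mu}\|_\beta\leq17/16.$ Since $w^{m,\mu}(\tau_m)=0,$ a continuity argument shows that \eqref{eq:final} holds on the whole of $[\tau_m,T_m].$

The continuous function $\mu\mapsto T_m^{-\beta}\|w_2^{m,\mu}(T_m)\|_{L^\infty}$ is therefore at most $1/16$ at $\mu=0,$ and at least $3/16$ at $\mu=1.$ Given $c\in[1/16,3/16],$ it takes the value $c$ at some $\mu_m.$

The data $v+U(\tau_m)$ are uniformly bounded and tend to $u_0$ in $L^2,$ and the forces tend to $0$ by \eqref{eq:Sigma}. By Proposition \ref{p:compact}, a subsequence of $u^{m,\mu_m}(\tau_m+\cdot)$ converges to a global solution $u^c$ of the unforced system \eqref{eq:ans}, with datum $u_0$ and with the stated regularity. The functions $w_2^{m,\mu_m}(T_m)$ converge in $L^2$ and are bounded in $C^{1/4},$ so they converge uniformly. Hence
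$$\|u_2^c(T_*)-v_2-U_2(T_*)\|_{L^\infty}=c\,T_*^\beta.$$
Distinct values of $c$ thus give distinct solutions.
\end{proof}

\section{Appendix}

\subsection{Product and kernel estimates}

The one-dimensional inequality $\|f\|_{L^\infty}^2\leq2\|f\|_{L^2}\|f'\|_{L^2},$ applied in $x_2$ to $f$ and in $x_1$ to $h,$ gives
\begin{equation}\label{eq:prod}
\|fh\|_{L^2}^2\leq4\|f\|_{L^2}\|\d_2f\|_{L^2}\|h\|_{L^2}\|\d_1h\|_{L^2}.
\end{equation}
The classical bound $\|f\|_{L^p}\leq C\sqrt p\,\|f\|_{H^1}$ (see e.g.\ the appendix of \cite{DP}) and a scaling argument yield
\begin{equation}\label{eq:GN}
\|f\|_{L^p}\leq C\sqrt p\,\|f\|_{L^2}^{\frac2p}\|\nabla f\|_{L^2}^{1-\frac2p}\quad\hbox{for }\ 2\leq p<\infty.
\end{equation}

\begin{lemma}
The operators $e^{t\d_1^2}\cA$ and $e^{t\d_1^2}\cB$ are convolutions with kernels of the form
\begin{equation}\label{eq:kernel}
t^{-\frac32}\Phi(x/\sqrt t),\qquad|\Phi(x)|\leq C(1+|x|)^{-3}.
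\end{equation}
For $1\leq p\leq q\leq\infty$ and $T\leq1,$ we have
\begin{gather}
\|e^{t\d_1^2}\cA f\|_{L^q}+\|e^{t\d_1^2}\cB f\|_{L^q}\leq Ct^{-\frac12-\frac1p+\frac1q}\|f\|_{L^p},\label{eq:smoothing}\\
\|\cH\cA G\|_{L^\infty_T(C^{1/4})}\leq C\|G\|_{L^\infty_T(L^8)}.\label{eq:HA}
\end{gather}
\end{lemma}

\begin{proof}
After a Fourier transform in $x_1,$ the operators $\cA$ and $\cB$ become the convolutions in $x_2$ with
\begin{equation}\label{eq:partial}
-\tfrac12\,\xi^2\sgn(x_2)\,e^{-|\xi||x_2|}\quad\hbox{and}\quad\tfrac i2\,\xi^2\sgn(\xi)\,e^{-|\xi||x_2|}.
\end{equation}
On each half-plane $\pm x_2>0,$ $\Phi$ is thus a linear combination of the integrals $\int_0^\infty\xi^2e^{-\xi^2-\xi z}\,d\xi$ with $z=|x_2|\pm ix_1.$ These are bounded, and three integrations by parts bound them by $C|z|^{-3}.$ This gives \eqref{eq:kernel}, and \eqref{eq:smoothing} follows by Young's inequality.

Finally, $\nabla\cA=\d_1^2(\nabla\d_2\Delta^{-1}),$ so that $\|\nabla e^{t\d_1^2}\cA f\|_{L^8}\leq Ct^{-1}\|f\|_{L^8}.$ Interpolating with \eqref{eq:smoothing}, we see that for $t\leq1,$ $e^{t\d_1^2}\cA$ maps $L^8$ to $B^{1/2}_{8,\infty}\hookrightarrow C^{1/4}$ with norm at most $Ct^{-3/4}.$ This proves \eqref{eq:HA}.
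\end{proof}

\subsection{A lower bound for the iterates}

To prove Lemma \ref{l:lower}, we follow a horizontal Fourier mode whose frequency is lowered exactly once by each of the strips $1,\dots,N.$ For a finite set $S$ of positive integers, let
$$\xi_S:=1+\sum_{n\in S}k_n,\qquad\sigma_S:=1+5\sum_{n\in S}k_n^2.$$
We write $\xi_N$ and $\sigma_N$ if $S=\{1,\dots,N\},$ $N\geq0.$ Our test function is
$$f(t,x):=1_{[1,2]}(k_N^2t)\,e^{i\xi_Nx_1}e^{-\xi_N|x_2|},\qquad\|f\|_\gamma\leq k_N^{2\gamma}.$$
By causality, $\cK^Nf$ is defined for all $t>0.$

\begin{proof}[Proof of Lemma \ref{l:lower}]
\emph{1. Selection of the terms.}
Write $\cK=\sum_{n\in\Z}(\cK_n^-+\cK_n^0+\cK_n^+),$ where the three terms come from $\cR_n$ and shift the horizontal frequency by $-k_n,$ $0$ and $k_n.$ By the proof of \eqref{eq:R}, the resulting expansion of $\cK^Nf$ converges normally.

We claim that $\sum_{n=1}^NK^n$ can be written as a sum of $N$ elements of $\{0\}\cup\{\pm K^n\}_{n\in\Z}$ in only one way, up to order. Indeed, assume that it equals $\sum e_nK^n$ with $e_n\in\Z$ and $\sum|e_n|\leq N.$ Set $d_n:=e_n-1_{[1,N]}(n).$ The numbers
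$$q_n:=K^{-n-1}\sum_{l\leq n}d_lK^l=-K^{-n-1}\sum_{l>n}d_lK^l$$
are integers, finitely many are nonzero, and $d_n=Kq_n-q_{n-1}.$ So $\sum|d_n|\geq(K-1)\sum|q_n|,$ and at most $2\sum|q_n|$ of the $d_n$ are nonzero. For those indices, $|e_n|-1_{[1,N]}(n)\geq|d_n|-2,$ while the left-hand side vanishes for the other ones. Summing up, we get $0\geq(K-5)\sum|q_n|.$ Hence $d=0,$ as claimed.

The coefficient of $e^{ix_1}$ in $\cK^Nf$ is therefore
$$h_N(t,x_2):=e^{-ix_1}\sum_\pi\cK^-_{\pi(1)}\cdots\cK^-_{\pi(N)}f,$$
where $\pi$ runs over the permutations of $\{1,\dots,N\}.$

\smallbreak\noindent\emph{2. Laplace transform.}
Let $k=k_n$ and $E_p:=e^{ipx_1-p^2t}.$ The part of $\cR_nw$ which lowers the frequency is
$$\frac{k^3\zeta_n^2}{2i}\bigl(E_{-2k}\cH(E_kw)-E_k\cH(E_{-2k}w)\bigr).$$
Denote the Laplace transform in time by a hat, and let $\mu_n$ be the probability measure $k\zeta^2(ky)\,dy.$ Let $\xi>0,$ and assume that $\cK_n^-(e^{i(\xi+k)x_1}h)=e^{i\xi x_1}h',$ where $h$ and $h'$ depend on $(t,x_2).$ The two terms in the bracket have Laplace transforms $e^{i\xi x_1}\widehat h(\sigma+5k^2)/D_\pm,$ with
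$$D_+:=\sigma+4k^2+(\xi+2k)^2,\qquad D_-:=\sigma+k^2+(\xi-k)^2.$$
Since $D_+-D_-=6k(\xi+k),$ Formula \eqref{eq:partial} gives
$$\widehat{h'}(\sigma,y)=-ic\int\sgn(y-y')\,e^{-\xi|y-y'|}\,\widehat h(\sigma+5k^2,y')\,d\mu_n(y'),\qquad c:=\frac{3k^3(\xi+k)\xi^2}{2(\sigma+\xi^2)D_+D_-}\cdotp$$
Let $c(S,n)$ be the value of $c$ at $(\xi,\sigma)=(\xi_S,\sigma_S).$ We always have $0<c(S,n)\leq1.$ If $S=\{1,\dots,n-1\},$ then $\xi_S\leq k/5$ and $\sigma_S\leq5\xi_S^2,$ whence $c(S,n)\geq1/120.$

Iterating from $(\xi,\sigma)=(1,1),$ we find that
\begin{equation}\label{eq:hN}
\widehat{h_N}(1,1)=(-i)^NZ_N\int_{k_N^{-2}}^{2k_N^{-2}}e^{-\sigma_Nt}\,dt,
\end{equation}
where, with $y_0:=1$ and $S_r:=\{\pi(1),\dots,\pi(r)\},$
$$Z_N:=\sum_\pi\int e^{-\xi_Ny_N}\prod_{r=1}^Nc(S_{r-1},\pi(r))\sgn(y_{r-1}-y_r)\,e^{-\xi_{S_{r-1}}|y_{r-1}-y_r|}\,d\mu_{\pi(r)}(y_r).$$
We agree that $Z_0=e^{-1}.$

\smallbreak\noindent\emph{3. A recursion for $Z_N.$}
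Given $\pi,$ let $m\in[0,N-1]$ be the largest integer such that $S_m=\{1,\dots,m\},$ and let $l:=N-m.$ Then $y_m>y_{m+1},$ so that the kernel linking these two variables factors as $e^{-\xi_my_m}e^{\xi_my_{m+1}}.$ Moreover, $\xi_my_{m+1}\leq1.$ Summing over $\pi(1),\dots,\pi(m),$ we get
$$Z_N=\sum_{l=1}^Nr_{N,l}\,Z_{N-l},$$
where $r_{N,l}$ is the sum of the contributions of the possible last blocks $(\pi(m+1),\dots,\pi(N)).$ For $l=1,$
$$r_{N,1}=c(\{1,\dots,N-1\},N)\int e^{-k_Ny}\,d\mu_N(y)\geq\frac{e^{-2}}{120}=:2c_0.$$

Let now $l\geq2.$ Consider a descent of the last block, that is, a step from $\pi(r-1)=n'$ to $\pi(r)=n<n'.$ There, $\xi_{S_{r-1}}\geq k_{n'}$ and $|y_{r-1}-y_r|\geq1/(2k_n),$ so that the kernel has modulus at most $e^{-K(n'-n)/2}.$ If $D$ is the sum of the lengths $n'-n$ of all descents, the contribution of the block thus has modulus at most $e^{1-KD/2}.$

By maximality of $m,$ for each $m<r<N$ some descent goes from a value $>r$ to a value $\leq r.$ Hence $D\geq l-1.$ The block is determined by the $l$ nonzero increments of the sequence $(m,\pi(m+1),\dots,\pi(N)),$ whose absolute values add up to at most $l+2D.$ So there are at most $2^l\binom{l+2D}l\leq4\cdot16^D$ blocks with a given $D.$ If $\eta:=16e^{-K/2}\leq1/2,$ we obtain
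$$|r_{N,l}|\leq8e\,\eta^{l-1}.$$
Choose $K$ so large that, in addition, $8e\sum_{l\geq2}(\eta/c_0)^{l-1}\leq c_0.$ An induction on $N$ then gives $Z_N\geq c_0Z_{N-1}>0.$

\smallbreak\noindent\emph{4. Conclusion.}
As $\sigma_N\leq6k_N^2,$ Equality \eqref{eq:hN} yields $|\widehat{h_N}(1,1)|\geq e^{-13}c_0^Nk_N^{-2}.$ On the other hand, $h_N$ is the mean value in $x_1$ of $e^{-ix_1}\cK^Nf,$ whence $|\widehat{h_N}(1,1)|\leq\Gamma(1+\gamma)\|\cK^N\|_\gamma\,k_N^{2\gamma}.$ Therefore
$$\|\cK^N\|_\gamma\geq\frac{e^{-13}}{\Gamma(1+\gamma)}\bigl(c_0K^{-2-2\gamma}\bigr)^N,$$
which proves the lemma.
\end{proof}

\end{document}
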